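\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Cb}{\overline{C}}
\newcommand{\Xb}{\overline{X}}
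\newcommand{\Gt}{\widetilde{\Gamma}}
\newcommand{\lhom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\alb}{alb}

\title[Azumaya maximal orders on affine varieties]{Unramified division algebras without Azumaya maximal orders on affine fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions in which a smooth affine complex variety can carry an unramified division algebra with no Azumaya maximal order. Antieau and Williams found such algebras in every dimension at least $6$, and left dimensions $3$, $4$ and $5$ open. For every even $n$, we use the Picard scheme of a curve over $\CC(t)$ to construct an example of degree $n$ in dimension $n+2$ whose Brauer class is analytically trivial. We also show that the dimension $n+2$ cannot be lowered. It follows that examples exist exactly in dimension at least $4$.
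\end{abstract}

\maketitle

\section{Introduction}

Let $\Br(X)$ denote the Brauer group of a regular integral noetherian scheme $X$. It embeds in the Brauer group of the function field, so a class $\alpha\in\Br(X)$ determines a central division algebra over that field; the division algebras obtained in this way are called \emph{unramified}. The degree of this algebra is the \emph{index} $\ind(\alpha)$, and the order of $\alpha$ is its \emph{period}. The division algebra contains an Azumaya maximal order over $X$ if and only if $\alpha$ is the class of an Azumaya algebra of degree $\ind(\alpha)$.

In 1960, Auslander and Goldman \cite{AG} proved that such an order exists when $X$ is affine of dimension at most $2$, and they asked whether the restriction on the dimension is needed. DeMeyer \cite{DeM} showed that it is not needed for semilocal rings. The question was answered by Antieau and Williams \cite[Theorem 1.1]{AW1}. For every odd $m>1$, they constructed a smooth affine complex variety of dimension $6$ with an Azumaya algebra of degree $2m$ and period $2$ that is not equivalent to any Azumaya algebra of degree $2$. In \cite{AW2} they obtained examples of any prime index $p$ in dimension $2p+2$.

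These examples are detected by the homotopy theory of classifying spaces. For index $2$, the obstruction lies in cohomological degree $6$, and an affine variety of dimension at most $5$ has no cohomology in that degree. Right after their theorem, Antieau and Williams leave open whether examples exist in dimensions $3$, $4$ and $5$. Our goal is to settle this problem, and we establish the following statement.

\begin{maintheorem}
Let $n\geq2$ be an even integer. Then:
\begin{enumerate}
\item[(a)] For every $d\geq n+2$ there are a smooth affine complex variety $U$ of dimension $d$ and a class $\alpha\in\Br(U)$, of period and index $n$, which is not the class of any Azumaya algebra of degree $n$.

\item[(b)] The class in item \textup{(a)} can be chosen to vanish in $H^2(U^{\rm an},\Oo^*)$.

\item[(c)] The bound in item \textup{(a)} is optimal. More generally, let $X$ be a smooth affine complex variety, let $\alpha\in\Br(X)$, and let $r$ be a positive multiple of $\ind(\alpha)$. If $\dim X\leq r+1$, then $\alpha$ is the class of an Azumaya algebra of degree $r$.

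\item[(d)] There is a smooth affine complex variety of dimension $d$ with an unramified division algebra containing no Azumaya maximal order if and only if $d\geq4$. For every such $d$ and every odd $m>1$, one can take a quaternion algebra whose class contains an Azumaya algebra of degree $2m$.
\end{enumerate}
\end{maintheorem}

The examples come from a space of pairs. Let $C$ be a curve of genus $n+1$ over $K=\CC(t)$. The Hilbert scheme $\operatorname{Sym}^{2n}C$ parametrizes line bundles of degree $2n$ together with a nonzero section up to scalars, and forgetting the section gives the Abel--Jacobi map to $\Pic^{2n}_{C/K}$. Its geometric fibers are projective spaces of dimension $n-1$, except for a single $\PP^n$ over the canonical bundle. We prove that, for a suitable curve, the parity of the number of jumping fibers depends only on the Brauer class of this fibration. Being odd, this number cannot be zero, and the conclusion survives the removal of a divisor with no points of odd degree.

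The Brauer class in question is the obstruction to the existence of a Poincar\'e bundle, studied by Mestrano and Ramanan \cite{MR} and by Ma \cite{Ma}. The device of removing a hypersurface over $\CC(t)$ and then spreading out over $\CC$ goes back to Mohan Kumar's construction of stably free modules \cite{MK}. Asok, Fasel and Hopkins \cite{AFH} used complements of hypersurfaces in a related way to find non-algebraizable vector bundles on affine fourfolds. For item (c), we adapt to twisted bundles the splitting arguments of Serre and of Murthy \cite{Mur}.

Section \ref{sec:prelim} gathers the facts that we need on twisted sheaves, degeneracy loci and algebraic cycles. In Section \ref{sec:picard} we choose the curve and prove the parity statement, Theorem \ref{thm:parity}, which is the core of the paper. Section \ref{sec:affine} passes to affine varieties and proves items (a) and (b) of the Main Theorem, while Section \ref{sec:low} proves items (c) and (d).

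\vspace{.4cm}
\noindent\textbf{Notation}:
Varieties are irreducible, and sheaves are denoted by calligraphic letters. We set $K\coloneqq\CC(t)$, fix an algebraic closure $\Kb$, and indicate base change to $\Kb$ by a bar. For a cohomology class $\theta$ of degree $2$, we write $\theta^{[i]}\coloneqq\theta^i/i!$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Twisted sheaves}\label{sec:twisted}

Let $X$ be a smooth quasi-projective variety over a field of characteristic zero. Let $\alpha\in\Br(X)$ be the class of an Azumaya algebra, and let $\cX\to X$ be a $\mathbb{G}_m$-gerbe with class $\alpha$. A coherent sheaf on $\cX$ has \emph{weight} $w$ if $\mathbb{G}_m$ acts on it through the $w$-th power. Weights add under tensor product, and the sheaves of weight $0$ are the sheaves on $X$. Sheaves of weight $1$ are called \emph{twisted}, and locally free twisted sheaves are called \emph{twisted bundles}. We denote the Grothendieck group of twisted bundles by $K_0(X,\alpha)$.

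\begin{proposition}\label{prop:twisted}
With this notation, the following statements hold.
\begin{enumerate}
\item[(a)] The class $\alpha$ contains an Azumaya algebra of degree $r$ if and only if there is a twisted bundle of rank $r$. Moreover, $w\alpha=0$ if and only if there is a line bundle of weight $w$.
\item[(b)] A coherent twisted sheaf on an open subset of $X$, or on its generic point, extends to $X$. Every coherent twisted sheaf on $X$ has a finite resolution by twisted bundles. In particular, the ranks of the elements of $K_0(X,\alpha)$ are exactly the multiples of $\ind(\alpha)$.
\item[(c)] If $X$ is affine, every epimorphism of twisted bundles splits.
\end{enumerate}
\end{proposition}

\begin{proof}
See \cite[Section 3.1]{Lie}; we recall the reason for (b) and (c). Let $\cV_0$ be a nonzero twisted bundle and let $\cA\coloneqq\lhom(\cV_0,\cV_0)$. The functor $\lhom(\cV_0,-)$ identifies coherent twisted sheaves with coherent right $\cA$-modules, and twisted bundles with locally projective modules. This gives (c). Coherent $\cA$-modules extend because coherent sheaves do. Each of them is a quotient of a sum of modules $\cA(-m)$, and the syzygies eventually become locally free because $X$ is smooth. Finally, the simple twisted sheaf on the generic point has rank $\ind(\alpha)$.
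\end{proof}

\subsection{Degeneracy loci}\label{sec:degeneracy}

Let $\cV$ and $\cW$ be twisted bundles of ranks $v\geq1$ and $v+r$. The lines in $\cV$ form a Severi--Brauer scheme $q\colon P\to X$, with a tautological twisted line bundle $\cT\subset q^*\cV$. Then
\[
\cH\coloneqq\lhom(\cT,q^*\cW)
\]
is an ordinary vector bundle of rank $v+r$ on $P$, and it is a quotient of $q^*\lhom(\cV,\cW)$. Note that $\dim P=\dim X+v-1$, so $\dim P=\rk\cH$ exactly when $\dim X=r+1$.

A morphism $\varphi\colon\cV\to\cW$ induces a section $\sigma_\varphi$ of $\cH$, whose zeros over a geometric point $x$ are the lines contained in $\ker\varphi(x)$. If $\sigma_\varphi$ has no zeros, then $\coker\varphi$ is a twisted bundle of rank $r$. When $\cV$ and $\cW$ are ordinary vector bundles, we have
\begin{equation}\label{eq:porteous}
q_*c_{v+r}(\cH)=c_{r+1}([\cW]-[\cV]);
\end{equation}
see \cite[Section 14.4]{Ful}.

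\subsection{Known results on cycles}

The next two theorems are used, respectively, to construct the examples and to prove that their dimension is minimal. The first is a form of the Noether--Lefschetz theorem.

\begin{theorem}\label{thm:NL}
Let $W$ be a smooth projective complex threefold, and let $\cM$ be a very ample line bundle such that $\omega_W\otimes\cM$ is globally generated. For a very general $S\in|\cM|$, the restriction $\Pic(W)\to\Pic(S)$ is an isomorphism.
\end{theorem}

\begin{proof}
See \cite[Theorem 1]{RS}.
\end{proof}

\begin{theorem}\label{thm:murthy}
Let $X$ be a smooth affine complex variety of dimension $d\geq3$. The group $\CH_0(X)$ is divisible and torsion-free. If $Z\subset X$ is a finite reduced subscheme with $[Z]=0$ in $\CH_0(X)$, then the ideal of $Z$ is generated by $d$ elements.
\end{theorem}

\begin{proof}
For the first assertion, which rests on Roitman's theorem \cite{Roi}, see \cite{BMS} and \cite[Section 2]{Mur}. For the second, see \cite[Section 3]{Mur}.
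\end{proof}

\section{Twisted bundles on the Picard scheme}\label{sec:picard}

Throughout Sections \ref{sec:picard} and \ref{sec:affine}, we fix an even integer $n\geq2$.

\subsection{Choice of the curve}

We need a curve over $K$ with few divisors, whose Jacobian has few Hodge classes.

\begin{lemma}\label{lem:curve}
There are a smooth projective geometrically connected curve $C$ of genus $n+1$ over $K$, and an isomorphism of fields $\Kb\simeq\CC$, with the following properties.
\begin{enumerate}
\item[(C1)] The degree of every Galois-invariant class in $\Pic(\Cb)$ is divisible by $2n$.
\item[(C2)] Regard $\Cb$ as a complex curve, and let $\theta$ be the principal polarization of its Jacobian. Every integral Hodge class of degree $2i$ on the Jacobian is an integer multiple of $\theta^{[i]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be a complex K3 surface whose Picard group is generated by a very ample line bundle $\Oo_Y(1)$ of degree $2n$; such surfaces exist since $2n\geq4$, see \cite{Huy}. Choose very general sections $s_0,s_1,s_2$ of $\Oo_Y(1)$, and let
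\[
S\subset\PP^1\times Y,\qquad S=\{s_0+ts_1+t^2s_2=0\}.
\]
This is a very general member of $|\Oo_{\PP^1}(2)\boxtimes\Oo_Y(1)|$. Let $C$ be the generic fiber of $S\to\PP^1$. It is smooth and geometrically connected, and it has genus $n+1$ by adjunction.

By Theorem \ref{thm:NL}, the group $\Pic(S)$ is generated by a fiber and by $\Oo_Y(1)$. Hence $\Pic(C)$ is generated by a line bundle of degree $2n$. Since $\Br(K)=0$ by Tsen's theorem, every Galois-invariant class in $\Pic(\Cb)$ comes from $\Pic(C)$. This proves (C1).

Since $H^1(Y,\mathbb{Q})=0$, the monodromy of the smooth hyperplane sections of $Y$ is Zariski dense in the symplectic group \cite[Th\'eor\`eme 4.4.1]{Del2}. For a very general hyperplane section, the Hodge classes of the Jacobian are fixed by a subgroup of finite index of the monodromy group \cite[Proposition 7.5]{Del1}. They are therefore symplectic invariants, that is, rational multiples of powers of $\theta$. The class $\theta^{[i]}$ is integral and indivisible, so a very general hyperplane section has the property stated in (C2). In particular, the fiber $S_{t_0}$ has this property for a very general $t_0\in\CC$.

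Let $k_0\subset\CC$ be a finitely generated field over which $S\to\PP^1$ is defined, and take such a $t_0$ transcendental over $k_0$. The isomorphism $k_0(t)\simeq k_0(t_0)$ extends to an isomorphism $\Kb\simeq\CC$, because both fields are algebraically closed and have the same transcendence degree over these subfields. It identifies $\Cb$ with $S_{t_0}$, which proves (C2).
\end{proof}

From now on, we fix this curve and this isomorphism. The latter is used only to speak of the Betti cohomology of varieties over $\Kb$. Let $J$ be the Jacobian of $C$. Property (C1) will be applied in the following form.

\begin{lemma}\label{lem:equivariant}
Let $m\in\ZZ$, and let $f\colon C(\Kb)\to J(\Kb)$ be a Galois-equivariant map such that $f(y)-f(x)=m(x-y)$ for all $x$ and $y$. Then $2n$ divides $m$.
\end{lemma}

\begin{proof}
The divisor class $f(x)+mx$ has degree $m$ and does not depend on $x$. Hence it is Galois-invariant, and (C1) applies.
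\end{proof}

\subsection{The Brauer class}\label{sec:brauer}

Set $X\coloneqq\Pic^{2n}_{C/K}$. This is a smooth projective variety of dimension $n+1$ over $K$, and the rational point $[\omega_C]$ identifies it with $J$. The stack $\cX$ of line bundles of degree $2n$ on $C$ is a $\mathbb{G}_m$-gerbe over $X$; let $\alpha$ be its class. The universal line bundle $\cL$ on $C\times\cX$ has weight $1$.

Let $p\colon C\times\cX\to\cX$ be the projection, and let $E$ be an effective canonical divisor on $C$. Then $p_*(\cL(E))$ and $p_*(\cL(E)|_E)$ are twisted bundles of ranks $3n$ and $2n$. In particular, $\alpha$ is the class of an Azumaya algebra, and
\[
\varepsilon\coloneqq[p_*(\cL(E))]-[p_*(\cL(E)|_E)]\in K_0(X,\alpha)
\]
is a class of rank $n$, namely the class of $Rp_*\cL$.

Each point $x\in C(\Kb)$ gives a twisted line bundle $\cL_x\coloneqq\cL|_{\{x\}\times\overline{\cX}}$. If $\cF$ is a bundle of weight $w$ on $\cX$, then
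\[
\cF_x\coloneqq\overline{\cF}\otimes\cL_x^{-w}
\]
is an ordinary bundle on $\Xb$. We use the same notation for classes in $K_0(X,\alpha)$. Since $\cF$ is defined over $K$, an element $\gamma$ of the Galois group carries $\cF_x$ to $\cF_{\gamma(x)}$. Moreover,
\begin{equation}\label{eq:change}
\cF_y\simeq\cF_x\otimes(\cL_x\otimes\cL_y^{-1})^{w},\qquad \cL_x\otimes\cL_y^{-1}\in\Pic^0(\Xb).
\end{equation}
Thus the Chern classes of $\cF_x$ in cohomology do not depend on $x$. For the class $\varepsilon$, they are given by Mattuck's formula \cite{Mat}, see also \cite[Chapter VIII, Section 2]{ACGH}:
\begin{equation}\label{eq:mattuck}
\ch(\varepsilon_x)=n-\theta,\qquad c(\varepsilon_x)=\exp(-\theta).
\end{equation}

Choose a divisor $B$ of degree $2n-1$ on $\Cb$, and let $a\colon\Cb\to\Xb$ be the map $y\mapsto\Oo(y+B)$. The pullback
\[
a^*\colon\Pic^0(\Xb)\longrightarrow\Pic^0(\Cb)=J(\Kb)
\]
does not depend on $B$, because translations act trivially on $\Pic^0(\Xb)$. It is therefore Galois-equivariant. The map $a$ is defined by the family $\Oo(\Delta+B\times\Cb)$ on $\Cb\times\Cb$, where $\Delta$ is the diagonal, so
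\begin{equation}\label{eq:autoduality}
a^*(\cL_x\otimes\cL_y^{-1})=x-y.
\end{equation}

\begin{lemma}\label{lem:linebundle}
Let $\cM$ be a line bundle of weight $w$ on $\cX$, and write the cohomology class of $\cM_x$ as $k\theta$, with $k\in\ZZ$. Then $2n$ divides $w+kn$.
\end{lemma}

\begin{proof}
The integer $k$ exists by (C2). By \eqref{eq:mattuck}, the line bundle $\det\varepsilon$ has weight $n$ and class $-\theta$. Hence $\cM'\coloneqq\cM\otimes(\det\varepsilon)^k$ has weight $w+kn$, and $\cM'_x\in\Pic^0(\Xb)$. The map $f(x)\coloneqq a^*\cM'_x$ is Galois-equivariant, and \eqref{eq:change} and \eqref{eq:autoduality} give
\[
f(y)-f(x)=(w+kn)(x-y).
\]
We conclude by Lemma \ref{lem:equivariant}.
\end{proof}

\begin{proposition}\label{prop:index}
The class $\alpha$ has period and index equal to $n$.
\end{proposition}

\begin{proof}
The index divides $\rk\varepsilon=n$ by Proposition \ref{prop:twisted}(b). By Lemma \ref{lem:linebundle}, the weight of every line bundle on $\cX$ is divisible by $n$, so $n$ divides the period. Since the period divides the index, both are equal to $n$.
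\end{proof}

\subsection{Parity of the top Chern class}

Lemma \ref{lem:linebundle} restricts the first Chern class of a twisted bundle. We obtain a second restriction by applying the same argument to zero-cycles. Let
\[
\alb\colon\CH_0(\Xb)\longrightarrow J(\Kb)
\]
be the sum map with respect to the origin $[\omega_C]$. It is Galois-equivariant, since the origin is rational. We first recall a classical computation.

\begin{lemma}\label{lem:albanese}
Let $\xi$ be a $1$-cycle on $\Xb$ with cohomology class $b\,\theta^{[n]}$, where $b\in\ZZ$. For every $\cM\in\Pic^0(\Xb)$, we have $\alb(c_1(\cM)\cdot\xi)=b\,a^*\cM$.
\end{lemma}

\begin{proof}
Suppose first that $\xi$ is an integral curve with normalization $\Gamma$. Then $\cM\mapsto\alb(c_1(\cM)\cdot\xi)$ is the composite homomorphism of abelian varieties
\[
\Pic^0(\Xb)\longrightarrow\Pic^0(\Gamma)\longrightarrow\overline{J}.
\]
On lattices it is, up to a universal sign, the cap product $H^1(\Xb,\ZZ)\to H_1(\Xb,\ZZ)$ with the class of $\xi$. By additivity, for an arbitrary $1$-cycle this homomorphism depends only on the cohomology class. By Poincar\'e's formula, we may therefore replace $\xi$ by $b$ times the curve $a(\Cb)$. For this curve, the homomorphism is $a^*$.
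\end{proof}

\begin{lemma}\label{lem:curveclass}
Let $e\in K_0(X,\alpha)$ have rank $r$, and write the cohomology class of $c_n(e_x)$ as $b\,\theta^{[n]}$. Then $2n$ divides $(r-n)b$.
\end{lemma}

\begin{proof}
By (C2), $b$ is an integer. Consider the Galois-equivariant map
\[
f(x)\coloneqq\alb\bigl(c_{n+1}(e_x)\bigr),
\]
where the Chern class is taken in the Chow ring. Given $x$ and $y$, set $\ell\coloneqq c_1(\cL_x\otimes\cL_y^{-1})$. From \eqref{eq:change} we get $c(e_y)=\sum_i c_i(e_x)(1+\ell)^{r-i}$, so that
\[
c_{n+1}(e_y)=c_{n+1}(e_x)+\ell\cdot\bigl((r-n)\,c_n(e_x)+\ell\cdot\zeta\bigr)
\]
for some $\zeta\in\CH^{n-1}(\Xb)$. The $1$-cycle $\ell\cdot\zeta$ is homologically trivial. Therefore, Lemma \ref{lem:albanese} and \eqref{eq:autoduality} give
\[
f(y)-f(x)=(r-n)b\,(x-y),
\]
and Lemma \ref{lem:equivariant} applies.
\end{proof}

We can now combine the two restrictions.

\begin{theorem}\label{thm:parity}
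For every class $e\in K_0(X,\alpha)$ of rank $n$, the integer $\deg c_{n+1}(e_x)$ is odd.
\end{theorem}

\begin{proof}
All characteristic classes in this proof are taken in cohomology. Write $c_1(e_x)=k\theta$. The line bundle $\det e$ has weight $n$, so $2n$ divides $n+kn$ by Lemma \ref{lem:linebundle}. Thus $k$ is odd.

The class $e'\coloneqq e+k\varepsilon$ has rank $n+kn$, and $c_1(e'_x)=0$. Write
\[
c_i(e'_x)=b_i\,\theta^{[i]},\qquad \ch_i(e'_x)=m_i\,\theta^{[i]}.
\]
The Chern character of a complex vector bundle on a product of circles is integral, by the K\"unneth formula in topological $K$-theory. Hence (C2) shows that all $b_i$ and $m_i$ are integers. We have $b_0=1$ and $m_1=b_1=0$. By Lemma \ref{lem:curveclass}, $2n$ divides $knb_n$, so $b_n$ is even.

Newton's identities $ic_i=\sum_{j=1}^i(-1)^{j-1}j!\,\ch_j\,c_{i-j}$ take the form
\[
b_i=\sum_{j=1}^{i}(-1)^{j-1}\frac{(i-1)!}{(i-j)!}\,m_j\,b_{i-j}\qquad(1\leq i\leq n+1).
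\]
For $j\geq3$, the coefficient is divisible by the even number $(i-1)(i-2)$. Since $m_1=0$, we obtain
\[
b_i\equiv(i-1)\,m_2\,b_{i-2}\pmod 2\qquad(2\leq i\leq n+1).
\]
It follows that $b_i$ is even for odd $i$, and that $b_i\equiv m_2\pmod2$ for even $i\geq2$. Since $n$ and $b_n$ are even, $m_2$ is even. Consequently, $b_i$ is even for every $i\geq1$.

Finally, \eqref{eq:mattuck} gives $c(e_x)=c(e'_x)\exp(k\theta)$. As $\deg\theta^{[n+1]}=1$, we conclude that
\[
\deg c_{n+1}(e_x)=\sum_{i=0}^{n+1}\binom{n+1}{i}b_i\,k^{n+1-i}\equiv k^{n+1}\equiv1\pmod2. \qedhere
\]
\end{proof}

\section{The affine examples}\label{sec:affine}

We keep the variety $X$ and the class $\alpha$ of Section \ref{sec:brauer}.

\subsection{Removing a divisor}

To preserve the parity obstruction on an affine open subset, we remove only points of even degree.

\begin{lemma}\label{lem:divisor}
There is an effective ample divisor $D\subset X$ whose closed points all have even degree over $K$.
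\end{lemma}

\begin{proof}
Embed $X$ in some $\PP^N_K$, let $M>N$ be a power of $2$, and set
\[
F\coloneqq x_0^M+t\,x_1^M+\dots+t^Nx_N^M.
\]
Let $L/K$ be an extension of odd degree. The ramification indices of the places of $L$ over $t=0$ add up to $[L:K]$, so there is a valuation $\nu\colon L^*\to\ZZ$ such that $\nu(t)$ is odd. For $x_i\in L^*$ we have $\nu(t^ix_i^M)\equiv i\,\nu(t)\pmod M$, and these residues are distinct for $0\leq i\leq N$. Thus the nonzero terms of $F$ have distinct valuations, and $F$ has no zero in $\PP^N(L)$.

In particular, $F$ does not vanish at the rational point $[\omega_C]$. Hence $D\coloneqq X\cap\{F=0\}$ is a divisor with the required properties.
\end{proof}

\begin{proposition}\label{prop:nobundle}
There is no twisted bundle of rank $n$ on the affine variety $X\setminus D$.
\end{proposition}

\begin{proof}
Assume that $\cE$ is such a bundle. By Proposition \ref{prop:twisted}(b), it extends to a coherent twisted sheaf on $X$, which has a finite resolution by twisted bundles $\cV_i$. Let $\cW$ and $\cV'$ be the sums of the terms of even and of odd index. After adding the same twisted bundle to both, we may assume that $\cV'\neq0$.

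By Proposition \ref{prop:twisted}(c), the resolution splits on $X\setminus D$, so $\cW\simeq\cV'\oplus\cE$ on this open set. For $m\gg0$, the inclusion of the first summand extends to a morphism
\[
\varphi\colon\cV\coloneqq\cV'(-mD)\longrightarrow\cW
\]
on $X$, which is injective on every fiber outside $D$.

We now use the notation of Section \ref{sec:degeneracy}. The scheme $P$, the bundle $\cH$ and the section $\sigma_\varphi$ are defined over $K$, and $\rk\cH=\dim P$. The top Chern class of $\cH$ is represented by a zero-cycle on the zero scheme of $\sigma_\varphi$, see \cite[Proposition 14.1]{Ful}. This scheme maps to $D$, so its closed points have even degree over $K$. Therefore, the top Chern class of $\cH$ has even degree.

On the other hand, we can compute this degree over $\Kb$, where $\cV$ and $\cW$ can be replaced by $\cV_x$ and $\cW_x$. By \eqref{eq:porteous}, it equals $\deg c_{n+1}(e_x)$ for $e\coloneqq[\cW]-[\cV]$. Since $e$ has rank $n$, this contradicts Theorem \ref{thm:parity}.
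\end{proof}

\subsection{Proof of the Main Theorem, item (a)}\label{sec:proof-a}

Let $S\to\PP^1$ be the fibration constructed in Lemma \ref{lem:curve}. Let $T\subset\mathbb{A}^1$ be a dense open subset over which it is smooth, and let $S_T$ be the preimage of $T$. The relative Picard scheme
\[
X_T\coloneqq\Pic^{2n}_{S_T/T}
\]
is a smooth complex variety of dimension $n+2$, and its generic fiber over $T$ is $X$. The relative Picard stack extends $\cX$, and $p_*(\cL\otimes\omega_{S_T/T})$ is a twisted bundle on it. Hence $\alpha$ extends to a class in $\Br(X_T)$, which we denote by the same letter.

After shrinking $T$, the affine open subset $X\setminus D$ of $X$ is the generic fiber of an affine open subset $U\subset X_T$. The varieties $U$ and $X$ have the same function field, so $\alpha|_U$ has period and index $n$ by Proposition \ref{prop:index}. An Azumaya algebra of degree $n$ in this class would give a twisted bundle of rank $n$ on $U$, and hence on $X\setminus D$. This is impossible by Proposition \ref{prop:nobundle}, which settles the case $d=n+2$.

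For larger $d$, we pull $\alpha$ back to $U\times\mathbb{A}^{d-n-2}$. A purely transcendental extension changes neither the period nor the index. An Azumaya algebra of degree $n$ in the new class would restrict to one on $U\times\{0\}$, so there is none. \qed

\subsection{Proof of the Main Theorem, item (b)}

It is enough to show that $\alpha$ vanishes in $H^2(X_T^{\rm an},\Oo^*)$. In this subsection, we work in the analytic topology.

The curve $T$ is Stein, and $S_T\to T$ is proper with one-dimensional fibers. The Leray spectral sequence therefore gives $H^2(S_T,\Oo)=0$, so every class in $H^2(S_T,\ZZ)$ is the first Chern class of a holomorphic line bundle. Since $T$ has the homotopy type of a graph, $H^2(S_T,\ZZ)$ surjects onto the second cohomology group of a fiber. Thus there is a holomorphic line bundle $\cN$ on $S_T$ of degree $1$ on the fibers.

On each fiber, $\cL\otimes\cN$ and $\cL$ have Euler characteristics $n+1$ and $n$. It follows that
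\[
\det Rp_*(\cL\otimes\cN)\otimes(\det Rp_*\cL)^{-1}
\]
is a holomorphic line bundle of weight $1$, which trivializes the gerbe. \qed

\section{Varieties of low dimension}\label{sec:low}

In this section, $X$ is an arbitrary smooth affine complex variety, $\alpha\in\Br(X)$, and $r\geq2$ is a multiple of $\ind(\alpha)$. By Proposition \ref{prop:twisted}(b), there are classes of rank $r$ in $K_0(X,\alpha)$. Each of them can be written as $[\cW]-[\cV]$, where $\cV$ and $\cW$ are twisted bundles of ranks $v\geq2$ and $v+r$.

We use the notation of Section \ref{sec:degeneracy}, and we call $\varphi\colon\cV\to\cW$ \emph{transverse} if $\sigma_\varphi$ is transverse to the zero section. Since $X$ is affine, the sections $\sigma_\varphi$ generate $\cH$, so transverse morphisms exist by Bertini's theorem. If $\dim X=r+1$ and $\varphi$ is transverse, then $\sigma_\varphi$ has finitely many zeros. They lie over distinct points of $X$, because the zeros in each fiber form a linear space. We denote this finite subset of $X$ by $Z(\varphi)$.

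\subsection{Removing the degeneracy points}

We first choose the bundles so that the cycle of degeneracy points is rationally equivalent to zero.

\begin{lemma}\label{lem:zerocycle}
If $\dim X=r+1$, there are twisted bundles $\cV$ and $\cW$ as above and a transverse morphism $\varphi\colon\cV\to\cW$ such that $[Z(\varphi)]=0$ in $\CH_0(X)$.
\end{lemma}

\begin{proof}
Let $\pi\colon B\to X$ be the scheme of lines in a fixed nonzero twisted bundle, and let $\cT_0$ be its tautological twisted line bundle. For $e\in K_0(X,\alpha)$, set $e_B\coloneqq\pi^*e\otimes\cT_0^{-1}\in K_0(B)$. If $e=[\cW]-[\cV]$ has rank $r$ and $\varphi\colon\cV\to\cW$ is transverse, then \eqref{eq:porteous}, applied on $B$, gives
\begin{equation}\label{eq:pullback}
\pi^*[Z(\varphi)]=c_{r+1}(e_B).
\end{equation}

Given a closed point $x\in X$, let $\kappa(x)\in K_0(X,\alpha)$ be the class of a resolution of a twisted sheaf of length $1$ supported at $x$. Then $\kappa(x)_B$ is the class of a line bundle on the fiber $\pi^{-1}(x)$, which has codimension $r+1$. By \cite[Section 15.3]{Ful}, its Chern classes $c_1,\dots,c_r$ vanish, and $c_{r+1}=(-1)^r\,r!\,\pi^*[x]$.

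Start with any class $e$ of rank $r$ and a transverse morphism $\varphi_0$ representing it. Since $\CH_0(X)$ is divisible, there is a zero-cycle $\sum a_i[x_i]$ such that
\[
[Z(\varphi_0)]+(-1)^r\,r!\sum a_i[x_i]=0.
\]
Write $e+\sum a_i\kappa(x_i)=[\cW]-[\cV]$, and choose a transverse $\varphi\colon\cV\to\cW$. By \eqref{eq:pullback} and the Whitney formula, $\pi^*[Z(\varphi)]=0$. Intersecting with a power of a relatively ample divisor and pushing forward, we see that $[Z(\varphi)]$ is a torsion class. It vanishes by Theorem \ref{thm:murthy}.
\end{proof}

\begin{lemma}\label{lem:removal}
Assume that $\dim X=r+1$, and let $\varphi\colon\cV\to\cW$ be transverse. If the ideal of $Z\coloneqq Z(\varphi)$ is generated by $r+1$ elements, then there is a morphism $\varphi'\colon\cV\to\cW$ such that $\sigma_{\varphi'}$ has no zeros.
\end{lemma}

\begin{proof}
We may assume that $Z\neq\varnothing$. Set $\sigma\coloneqq\sigma_\varphi$, and let $\tilde z\in P$ be the zero of $\sigma$ over a point $z\in Z$.

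\smallskip
\noindent\emph{Step 1: a curve through $Z$.}
Let $f_1,\dots,f_r,u$ generate the ideal of $Z$. After replacing $f_i$ by $f_i+a_iu$ for general $a_i\in\CC$, the scheme
\[
\Gamma\coloneqq\{f_1=\dots=f_r=0\}
\]
is a smooth, possibly disconnected, curve. Indeed, where $u\neq0$ this follows from generic smoothness of the map $(f_1/u,\dots,f_r/u)$, and at the points of $Z$ the functions $f_1,\dots,f_r,u$ are local coordinates. The divisor of $u$ on $\Gamma$ is $Z$, and the $f_i$ trivialize the normal bundle $N_{\Gamma/X}$. Since $\Br(\Gamma)=0$, we can fix a twisted line bundle on $\Gamma$ and regard $\cV|_\Gamma$ and $\cW|_\Gamma$ as ordinary bundles. Set $\cM\coloneqq\det\cW|_\Gamma\otimes(\det\cV|_\Gamma)^{-1}$.

\smallskip
\noindent\emph{Step 2: lifting the curve to $P$.}
For $z\in Z$, the derivative $d\sigma\colon T_{\tilde z}P\to\cH(\tilde z)$ is an isomorphism. Trivializing $\det T_zX$ by the coordinates above, we can view its determinant as a nonzero element
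\[
\lambda_z\in\cM(z)\otimes(\ker\varphi(z))^{-r}.
\]
The Picard group of the smooth affine curve $\Gamma$ is divisible, so there are a line bundle $\cN$ on $\Gamma$ and a nowhere vanishing section $\lambda$ of $\cM\otimes\cN^{-r}$. Extracting $r$-th roots, we choose isomorphisms $\cN(z)\simeq\ker\varphi(z)$ carrying $\lambda(z)$ to $\lambda_z$. Since $v\geq2$, a general morphism $\cN\to\cV|_\Gamma$ with these values on $Z$ vanishes nowhere. It defines a section $\Gt\subset P$ over $\Gamma$ that passes through all the points $\tilde z$.

The restriction of $\sigma$ to $\Gt$ vanishes exactly at these points, and to first order. Hence $\sigma|_{\Gt}=u\tau_0$, where $\tau_0$ is a nowhere vanishing section of $\cH|_{\Gt}=\lhom(\cN,\cW|_\Gamma)$.

\smallskip
\noindent\emph{Step 3: a second morphism.}
We claim that there is $\psi\colon\cV\to\cW$ such that $\tau\coloneqq\sigma_\psi$ satisfies:
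\begin{enumerate}
\item[(i)] $\tau|_{\Gt}=\tau_0$, so that $\sigma-u\tau$ vanishes on $\Gt$;
\item[(ii)] $\sigma$ and $\tau$ are linearly independent at every point of $q^{-1}(\Gamma)\setminus\Gt$;
\item[(iii)] the derivative of $\sigma-u\tau$ induces an isomorphism $\delta\colon N_{\Gt/P}\to\cH|_{\Gt}/\Oo\tau_0$.
\end{enumerate}

We first choose $\psi$ on $\Gamma$. Write $\cV|_\Gamma=\cN\oplus\cV'$. Let $\psi$ be $\tau_0$ on $\cN$, and on $\cV'$ let it be a general element of a finite-dimensional space of sections generating $\lhom(\cV',\cW|_\Gamma)$. Extend it arbitrarily to $X$. Then (i) holds. At a point of $q^{-1}(\Gamma)\setminus\Gt$, the value of $\sigma$ is nonzero and the value of $\tau$ can be prescribed freely. Linear dependence is a condition of codimension $v+r-1>v=\dim q^{-1}(\Gamma)$, so (ii) holds.

At a point $\tilde z$, the map $\delta$ is induced by $d\sigma$. It is an isomorphism there, since $d\sigma$ sends the tangent line of $\Gt$ onto the line spanned by $\tau_0$. The restriction of $\delta$ to the relative tangent bundle $\lhom(\cN,\cV')\subset N_{\Gt/P}$ is induced by
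\[
\varphi-u\psi\colon\cV'\longrightarrow\cW|_\Gamma/\tau_0(\cN).
\]
This morphism is injective on the fibers over $Z$, by the previous remark. It is also injective on the fibers over $\Gamma\setminus Z$, where it is general, because non-injectivity has codimension $r+1>1$. Therefore, the cokernel $\cG$ of the restriction of $\delta$ is locally free of rank $r$, and $\det\cG\simeq\cM\otimes\cN^{-r}$. Condition (iii) now says that the induced map
\[
\bar\delta\colon\Oo_\Gamma^{\oplus r}=N_{\Gamma/X}\longrightarrow\cG
\]
is an isomorphism.

For $z\in Z$, we have $\det\bar\delta(z)=\pm\lambda_z=\pm\lambda(z)$, with a sign that does not depend on $z$. A bundle with trivial determinant on a smooth affine curve is free, so there is an isomorphism $\delta_0\colon\Oo_\Gamma^{\oplus r}\to\cG$ with determinant $\pm\lambda$, for the same sign. The map $\mathrm{SL}_r(\Oo(\Gamma))\to\prod_{z\in Z}\mathrm{SL}_r(\CC)$ is surjective, because its target is generated by elementary matrices. We may thus assume that $\delta_0$ and $\bar\delta$ agree on $Z$, that is,
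\[
\bar\delta-\delta_0=u\,(g_1,\dots,g_r),\qquad g_i\in H^0(\cG).
\]
Lift $g_i$ to $\psi_i\in\Hom(\cV,\cW)$ along the surjections $\Hom(\cV,\cW)\to\Hom(\cN,\cW|_\Gamma)\to H^0(\cG)$. Replacing $\psi$ by $\psi+\sum f_i\psi_i$ does not change $\psi|_\Gamma$, and it replaces $\bar\delta$ by $\delta_0$. This proves the claim.

\smallskip
\noindent\emph{Step 4: conclusion.}
Let $\Sigma\subset P$ be the closed set where $\sigma$ and $\tau$ are linearly dependent. Near $\Gt$, it is the zero locus of the image of $\sigma-u\tau$ in $\cH/\Oo\tau$, so (iii) shows that $\Gt$ is open in $\Sigma$. Since $q$ is proper, $\Gamma'\coloneqq q(\Sigma\setminus\Gt)$ is closed in $X$, and it is disjoint from $\Gamma$ by (ii).

Choose a regular function $s$ on $X$ with $s=1-u$ on $\Gamma$ and $s=0$ on $\Gamma'$, and set $\varphi'\coloneqq\varphi+s\psi$. The section $\sigma_{\varphi'}=\sigma+s\tau$ does not vanish outside $\Sigma$. On $\Sigma\setminus\Gt$ it equals $\sigma$, whose zeros all lie on $\Gt$. On $\Gt$ it equals $\tau_0$. Hence it has no zeros.
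\end{proof}

\subsection{Proof of the Main Theorem, items (c) and (d)}

We begin with item (c). If $r=1$, then $\alpha=0$ and there is nothing to prove, so let $r\geq2$. If $\dim X\leq r$, then $\dim P<\rk\cH$, and $\sigma_\varphi$ has no zeros for any transverse $\varphi$. If $\dim X=r+1$, take $\varphi$ as in Lemma \ref{lem:zerocycle}. By Theorem \ref{thm:murthy}, the ideal of $Z(\varphi)$ is generated by $r+1$ elements, so Lemma \ref{lem:removal} applies. In both cases, we obtain a morphism $\cV\to\cW$ whose cokernel is a twisted bundle of rank $r$. By Proposition \ref{prop:twisted}(a), this proves item (c).

We turn to item (d). If $\dim X\leq3$ and $\alpha\neq0$, then $\dim X\leq\ind(\alpha)+1$, so item (c) provides an Azumaya maximal order. For $d\geq4$, item (a) with $n=2$ gives an unramified quaternion division algebra with no such order. Its class is pulled back from the fourfold $U$ of Section \ref{sec:proof-a}. By item (c), the class $\alpha|_U$ contains an Azumaya algebra of degree $2m$ for every $m\geq2$, which completes the proof. \qed

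\medskip

Our construction uses that $n$ is even, and it does not decide whether the bound in item (c) is optimal for classes of odd index. We leave this question open.

\end{document}
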